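\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}

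\title[Minimal Ramification for Simple Groups]{The Minimal Ramification Problem for Simple Groups over Large Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large number field version of the Boston--Markin conjecture for most finite simple groups: over every sufficiently large number field, such a group has infinitely many realizations ramified at a single prime.
Our proof involves specializing twisted three-point covers at prime values of a binary cubic form.
\end{abstract}

\maketitle

\section{Introduction}

For a nontrivial finite group $G$, let $d_\lhd(G)$ be the least number of conjugacy classes needed to generate $G$.
By a $G$-extension we mean a Galois extension of fields with group isomorphic to $G$.
A tamely ramified $G$-extension of $\Q$ has at least $d_\lhd(G)$ ramified primes, and Boston and Markin \cite{BM} predict that this bound is attained.

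\begin{conj} \label{BMconj}
Some tamely ramified $G$-extension of $\Q$ has exactly $d_\lhd(G)$ ramified primes.
\end{conj}

The quantitative form of the conjecture, see \cite{BM, Shu}, predicts an abundance of such extensions.
For a simple group it predicts in particular infinitely many $G$-extensions with just one ramified prime.

Over function fields much is known once the base field is large in terms of $G$.
Shusterman \cite{Shu} proved a quantitative form over $\mathbb F_q(T)$ in the limit $q \to \infty$, and Ellenberg--Shusterman \cite{ES} counted extensions with one ramified prime for every fixed large $q$ coprime to $|G|$.

Over number fields, the conjecture is known for semiabelian nilpotent groups \cite{KS, KNS}, and there are many individual examples ramified at one prime \cite{JR}.
For nonsolvable groups the general method, developed by Bary-Soroker and Schlank \cite{BSS}, is to specialize a branched cover of $\PP^1$.
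The primes at which the specialization meets the branch locus then tend to ramify.
For a cover with three rational branch points, theorems on linear patterns in the primes (see \cite{Kai} for number fields) leave three ramified primes outside a fixed set.
A single prime has been obtained for symmetric groups under Schinzel's Hypothesis H \cite{Pl}.
As \cite{Shu} stresses, getting down to one prime means facing the parity barrier.

We get down to one prime unconditionally for most simple groups, with a large number field in the role of the large finite field.

\begin{thm} \label{Main}
Let $G$ be a nontrivial finite group generated by elements $g_1, g_2$ with $g_1^3 = g_2^3 = 1$, and suppose that the conjugates of $g_1g_2$ generate $G$.
Then there exists a number field $k_0$ such that every number field $k \supseteq k_0$ has infinitely many tamely ramified $G$-extensions that are ramified at exactly one prime and split completely at infinity.

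More precisely, for large $X$, at least $c X^{2/3}/\log X$ primes of $k$ of norm at most $X$ occur as the ramified prime of such an extension, where $c > 0$ depends on $G$ and $k$.
\end{thm}

One prime is optimal for an infinite family, since by Hermite's theorem $k$ has only finitely many unramified $G$-extensions.

The assumption on $g_1g_2$ is automatic for perfect $G$, because the quotient of $G$ by the normal closure of $g_1g_2$ is cyclic.
If a perfect group is generated by an involution $g$ and an element $g_1$ of order $3$, then it is also generated by $g_1$ and $gg_1g$, as these generate a subgroup of index at most $2$.
The theorems of Miller \cite{Mil}, Liebeck--Shalev \cite{LS}, and L\"ubeck--Malle \cite{LM} on generation by elements of orders $2$ and $3$ therefore give the following.

\begin{cor} \label{Simple}
The conclusion of Theorem \ref{Main} holds for the alternating group $A_n$ for every $n \geq 9$.
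It holds for all but finitely many nonabelian finite simple groups outside the families ${}^2B_2(2^f)$, $\mathrm{PSp}_4(2^f)$, and $\mathrm{PSp}_4(3^f)$.
\end{cor}

Theorem \ref{Main} comes from a result that is valid over every number field.

\begin{defi}
A $G$-cover over $k$ is a Galois cover $\pi \colon C \to \PP^1_k$ with group $G$, where $C$ is a smooth projective geometrically connected curve.
For $t \in \PP^1(k)$ outside the branch locus we write $K_t$ for the splitting field of $\pi^{-1}(t)$.
\end{defi}

\begin{thm} \label{Spec}
Let $\pi$ be a $G$-cover over a number field $k$ whose branch locus is a single closed point of degree $3$, and let $t_0 \in \PP^1(k)$.
Then there are $\gg X^{2/3}/\log X$ primes $\fp \nmid |G|$ of $k$ of norm at most $X$ for which some $K_t$ is a $G$-extension whose ramified places (finite and infinite) are exactly $\fp$ and those of $K_{t_0}$.
\end{thm}

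Here is a sample consequence over $\Q$.

\begin{cor} \label{Monster}
There is a finite set of primes $S$ such that infinitely many Galois extensions of $\Q$ have the Monster as their group and exactly one ramified prime outside $S$.
\end{cor}

The parity barrier is overcome by the following count of primes.

\begin{thm} \label{Primes}
Let $k$ be a number field of degree $m$ with ring of integers $\OO$, and let $L = k(\theta)$ be a cubic extension with $\theta \in \OO_L$.
Put $\Gamma = \OO + \OO\theta$.
There exists $\kappa > 0$ such that for every smooth compactly supported function $\Phi \geq 0$ on $(L \otimes \R)^\times$ we have
\[
\sum_{\alpha \in \Gamma} \Phi(\alpha/H) \Lambda(\alpha\OO_L) = \Big(\kappa \int_{\Gamma \otimes \R} \Phi + o(1)\Big) H^{2m}, \quad H \to \infty.
\]
Here $\Lambda$ is the von Mangoldt function on the ideals of $\OO_L$, and $\Gamma$ has covolume $1$.
\end{thm}

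For $k = \Q$, prime values of binary cubic forms were found by Heath-Brown \cite{HB} and Heath-Brown--Moroz \cite{HBM}.
We need an arbitrary $k$, so we give a full proof.
Its strategy, and in particular the treatment of bilinear sums by cross products and the large sieve, is Heath-Brown's.
The use of successive minima for sums over multiples is as in Maynard \cite{May}.

\begin{remark}
We do not prove Conjecture \ref{BMconj} over $\Q$ for these groups, and we obtain a lower bound rather than the asymptotic count of its quantitative form.
The symmetric groups and the Suzuki groups are not generated by elements of order $3$, so they are not covered.
\end{remark}

\section{Sketch of a Proof of Theorem \ref{Main}}

The triple $(g_1, g_2, (g_1g_2)^{-1})$ gives a $G$-cover of the $u$-line branched at $0, \infty, 1$.
Pulling it back along $u = cs^3$ removes the branching at $0$ and $\infty$.
If $c$ is not a cube in $k$, the three remaining branch points form a single Galois orbit.
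Outside a finite set, the primes ramified in a specialization then divide the value of one irreducible cubic form.

To deal with the finite set we need one unramified fiber.
For large $k$ the fiber over $s = 0$ splits over $k(c^{1/3})$, so it suffices to choose $c$ with $k(c^{1/3})/k$ unramified.
We put a field with an infinite $3$-class field tower inside $k_0$, and such a $c$ then exists in every $k \supseteq k_0$.

To prove Theorem \ref{Primes}, we compare the ideals generated by elements of $\Gamma$ with all ideals of norm about $X = H^{3m}$.
In Section \ref{SecI} we count multiples of ideals of norm up to almost $X^{2/3}$.
In Section \ref{SecII} we bound bilinear sums in which one factor has norm between $X^{1/3+\delta}$ and $X^{1/2-\delta}$.
These ranges just fail to cover Vaughan's identity.
In Section \ref{SecSieve} we sift out the small primes first, after which the missing ranges contribute little.
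The applications are deduced in Section \ref{SecProof}.

\section{Ideals and Their Distribution}

\subsection{Notation}

Until the end of Section \ref{SecSieve} we keep the setting of Theorem \ref{Primes}, and implied constants may depend on $k, \theta, \Phi$.
We put
\[
X = H^{3m}, \quad \LL = \log X, \quad \Pi = k + k\theta, \quad L_\R = L \otimes \R.
\]
The letters $\fa, \fb, \fc, \fn, \fP$ denote ideals of $\OO_L$, and $\fd, \fp, \fq, \fr, \ft$ denote ideals of $\OO$.
We write $\Nm$ for the absolute value of the norm to $\Q$, and $d(\cdot)$ for the number of divisors.
The size $|x|$ of an element is the largest absolute value of a conjugate.
A bound involving $\LL^{-A}$ is asserted for every fixed $A$.

We fix a small $\tau > 0$ and put $P = X^\tau$ and $P_0 = \exp(\sqrt{\LL})$.
An ideal is \emph{$Y$-rough} if its norm has no prime factor below $Y$.
An ideal of norm $O(X)$ has $O_\tau(1)$ divisors that are $P$-rough.

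Since $\Nm$ is homogeneous and does not vanish on the support of $\Phi$, there is a smooth compactly supported $h \geq 0$ on $(0,\infty)$ with
$\int_{\Gamma \otimes \R} \Phi(\alpha) F(\Nm\alpha)\, d\alpha = \int hF$ for every continuous $F$.
We shall compare the sequences
\[
a(\fn) = \sum_{\alpha \in \Gamma, \ \alpha\OO_L = \fn} \Phi(\alpha/H), \qquad b(\fn) = X^{-1/3} h(\Nm\fn/X).
\]
A dilate of a fixed compact subset of $L_\R^\times$ contains $O(1)$ generators of any ideal, so $a(\fn) \ll 1$.

\subsection{Standard Estimates}

A (unitary) Hecke character of $L$ has \emph{size at most $T$} if the norm of its modulus and all its archimedean parameters are at most $T$ in absolute value.
We call it \emph{principal} if it is of the form $\fn \mapsto \Nm\fn^{i\sigma}$.
Let $c_L$ be the residue of $\zeta_L$ at $1$.
We use the following facts.

\begin{enumerate}

\item[(F1)] (Minkowski.) A fractional ideal $\fd$ of $k$ has a $\mathbb Z$-basis of elements of size $\asymp \Nm\fd^{1/m}$.
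So a coset of $\fd$ has $\ll 1 + R^m/\Nm\fd$ elements of size at most $R$.

\item[(F2)] (Hecke, Landau.) For a primitive $\chi$ of size at most $T$, where $T \geq 2$, the sum of $\chi(\fn)$ over $\Nm\fn \leq t$ is $O(T^{O(1)} t^{1-\gamma})$ for some $\gamma = \gamma(L) > 0$, plus the main term $c_L \int_0^t s^{i\sigma} ds$ if $\chi = \Nm^{i\sigma}$.

\item[(F3)] (Siegel--Walfisz, in the form of \cite{Mit}.) For a nonprincipal $\chi$ of size at most $(\log t)^B$, the sum of $\chi(\fP)$ over the primes with $\Nm\fP \leq t$ is $\ll_{A,B} t (\log t)^{-A}$.

\item[(F4)] (The fundamental lemma, \cite[Lemma 6.3]{IK}.) In a sieve of bounded dimension by the primes below $Y$, there are upper and lower bound sieve weights of level $Y^s$, $s \geq 1$, bounded by $1$, whose main terms have relative error $O(e^{-s})$.

\item[(F5)] (The large sieve, \cite{Hux}.) Let $(v_z)$ be supported on the points of size $O(Z)$ of a fixed lattice of rank $n$, and let $\widehat v$ be its Fourier transform on the dual torus.
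If each point of a finite subset $\Xi$ of this torus is within $1/Z$ of at most $K$ points of $\Xi$, then
$\sum_{\xi \in \Xi} |\widehat v(\xi)|^2 \ll K Z^n \sum_z |v_z|^2$.

\item[(F6)] (Van der Corput, see \cite{Lan}.) For a polynomial $F \in \mathbb Z[x_1, \dots, x_n]$ and a fixed $j$, the sum of $d(F(x))^j$ over the $x \in \mathbb Z^n$ with $|x| \leq H$ and $F(x) \neq 0$ is $\ll H^n (\log H)^{O(1)}$.

\end{enumerate}

By (F1), the lattice $\fd\Gamma$ has $\ll X^{2/3}/\Nm\fd^2$ nonzero elements of size $O(H)$. Hence
\begin{equation} \label{Imprim}
\#\{\alpha \in \Gamma : 0 < |\alpha| \ll H, \ \alpha \in \fp\Gamma \text{ for some prime } \fp \text{ with } \Nm\fp \geq Y\} \ll X^{2/3}/Y.
\end{equation}

\subsection{Local Densities}

For a prime number $p$, let $g(p)$ be the proportion of the $\alpha \in \Gamma/p\Gamma$ with $p \mid \Nm\alpha$.
We have $g(p) < 1$ because $1 \in \Gamma$.
For large $p$, the image of $\Gamma$ in a quotient of $\OO_L/p\OO_L$ contains $1$ and generates that quotient as a ring.
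So the image has at least $p^2$ elements whenever the quotient does.
Inclusion--exclusion gives $g(p) = \nu_p/p + O(p^{-2})$, where $\nu_p$ is the number of primes of $L$ of norm $p$.
Put
\[
V(Y) = \prod_{p < Y} \prod_{\fP \mid p} \Big(1 - \frac{1}{\Nm\fP}\Big), \qquad V'(Y) = \prod_{p<Y} (1 - g(p)).
\]
It follows that there is a $\kappa > 0$ with
\begin{equation} \label{Kappa}
V'(Y) = \kappa c_L V(Y)(1 + O(1/Y)) \asymp 1/\log Y.
\end{equation}
This is the constant in Theorem \ref{Primes}.

\section{Sums over Multiples} \label{SecI}

\begin{prop} \label{TypeI}
For every $\delta > 0$ there exists $\epsilon > 0$, independent of $\tau$, with the following property.
Let $Y \in \{P_0, P\}$ satisfy $Y \leq X^\epsilon$.
Let $u(\fa) \ll \LL^{O(1)}$ be supported on $P$-rough ideals of norm $O(X^{2/3-\delta})$.
Let $F_\fa$ be smooth functions that, on a fixed neighborhood of the support of $h$, are bounded by $1$ and have each derivative bounded by $X^{o(1)}$ uniformly in $\fa$.
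Then for each of $c = a$ and $c = \kappa b$ we have
\begin{multline*}
\sum_\fa u(\fa) \sum_{\fb \ Y\text{-rough}} c(\fa\fb) F_\fa\Big(\frac{\Nm(\fa\fb)}{X}\Big) \\ =
X^{2/3} V'(Y) \sum_\fa \frac{u(\fa)}{\Nm\fa} \Big( \int hF_\fa + O\big(e^{-\epsilon\LL/\log Y} + Y^{-1}\big) \Big) + O(X^{2/3-\epsilon'}).
\end{multline*}
Here $\epsilon' > 0$ depends on $\delta$ and $\tau$, and the first implied constant is independent of $\tau$.
\end{prop}

\begin{proof}
By linearity we may assume that $F_\fa \geq 0$.
For $c = \kappa b$, the ideal $\fb$ runs over all $Y$-rough ideals in a range of norms $\gg X^{1/3}$, so the formula follows from (F2), (F4), and \eqref{Kappa}.
We turn to $c = a$.

Call $\fa$ \emph{admissible} if $\OO \to \OO_L/\fa$ is surjective.
Suppose that a $P$-rough $\fa$ divides $\alpha = x + y\theta$, and that no prime of $k$ below $\fa$ divides both $x$ and $y$.
Then $y$ is invertible modulo $\fa$ and $\theta \equiv -x/y$.
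As $\fa$ is prime to the index of $\OO[\theta]$ in $\OO_L$, it is admissible.
So by \eqref{Imprim} the inadmissible $\fa$ contribute $\ll X^{2/3-\tau+o(1)}$ to the left hand side.
They contribute no more to the right hand side, since each of them has a divisor of norm at least $\Nm\fp^2$ dividing $\fp\OO_L$, for some $\fp$ with $\Nm\fp \geq P$.

Take an admissible $\fa$ with $D \leq \Nm\fa < 2D$.
The $\OO$-module $\Gamma \cap \fa$ has index $\Nm\fa$ in $\Gamma$.
Let $\lambda_1 \leq \dots \leq \lambda_{2m}$ be its successive minima.
Multiplying by a basis of $\OO$ shows that $\lambda_m \ll \lambda_1$ and $\lambda_{2m} \ll \lambda_{m+1}$, so $(\lambda_1\lambda_{2m})^m \asymp D$.
We note that $D^{1/(2m)} \ll H^{1-3\delta/2}$.

Consider first those $\fa$ with $\lambda_1 \asymp \lambda$, where $\lambda \leq D^{1/(2m)} H^{-\delta/2}$.
Each divides a nonzero element of $\Gamma$ of size $O(\lambda)$, so there are at most $\lambda^{2m} X^{o(1)}$ of them.
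For each, $\Gamma \cap \fa$ has $\ll (H/\lambda)^m + H^{2m}/D$ points of size $O(H)$.
These ideals thus contribute at most
\[
X^{o(1)} \big(\lambda^m H^m + \lambda^{2m} H^{2m}/D\big) \ll H^{2m - m\delta + o(1)}
\]
to either side, which is acceptable after summing over dyadic $\lambda$ and $D$.

For the remaining $\fa$ we have $\lambda_{2m} \ll H^{1-\delta}$.
Let $n \leq H^{\delta/2}$ be a product of distinct primes below $Y$.
It is prime to $\Nm\fa$, so $\Gamma \cap \fa$ surjects onto $\Gamma/n\Gamma$.
The lattice $n(\Gamma \cap \fa)$ has a basis of size $\ll H^{1-\delta/2}$, so Poisson summation on each of its cosets gives
\[
\sum_{\alpha \in \Gamma \cap \fa, \ n \mid \Nm\alpha} \Phi(\alpha/H) F_\fa(\Nm\alpha/X) = \frac{X^{2/3}}{\Nm\fa} \prod_{p \mid n} g(p) \int hF_\fa + O(X^{-2}).
\]
The ideal $\alpha\fa^{-1}$ is $Y$-rough exactly when $\Nm\alpha$ has no prime factor below $Y$.
We conclude by applying (F4) with level $H^{\delta/2}$.
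\end{proof}

\section{Bilinear Sums} \label{SecII}

In this section implied constants may depend on $\tau$ and $\delta$.

\begin{defi}
Let $v(\fb) \ll \LL^2$ be supported on $P_0$-rough ideals with norm in $[N/4, 4N]$.
We call $v$ \emph{balanced} if for every fixed $B$ we have
\[
\sum_{\Nm\fb \leq t} v(\fb)\chi(\fb) \ll_{A,B} N\LL^{-A},
\]
uniformly in $t$ and in Hecke characters $\chi$ of size at most $\LL^B$, principal or not.
\end{defi}

\begin{prop} \label{TypeII}
Let $X^{1/3+\delta} \ll N \ll X^{1/2-\delta}$, let $v$ be balanced, and let $u(\fa) \ll \LL^2$ be supported on $P$-rough ideals.
Then for each of $c = a$ and $c = b$ we have
\[
\sum_{\fa, \fb} u(\fa) v(\fb) c(\fa\fb) \ll X^{2/3} \LL^{-A}.
\]
\end{prop}

For $c = b$ this follows by partial summation in $\fb$.
The rest of the section treats $c = a$.
We put
\[
Z = N^{1/(3m)}, \quad W = H/Z, \quad Q = Z^2/W,
\]
and record that
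\begin{equation} \label{Sizes}
H^{3\delta} \ll Q \ll ZH^{-2\delta}, \qquad X^{2/3} Q^m = Z^{6m} Q^{-m} = X^{4/3} W^{-3m}.
\end{equation}

\begin{lem} \label{Incidence}
Fix an $\OO$-lattice $\fM \subset L$ and a compact set $\mathcal K \subset L_\R^\times$.
Let $I(\fd)$ be the number of pairs $(w,z) \in \fd\fM \times \OO_L$ with $w/W, z/Z \in \mathcal K$ and $wz \in \Pi$.
Then $I(\OO) \ll X^{2/3}\LL^{O(1)}$ and $I(\fd) \ll X^{2/3+o(1)}/\Nm\fd^2$.
\end{lem}

\begin{proof}
Fix a positive integer $n$ with $n\fM \subseteq \OO_L$.
Then $\alpha = nwz$ is a nonzero element of $\fd(\Pi \cap \OO_L)$ of size $O(H)$, and there are $\ll X^{2/3}/\Nm\fd^2$ such elements.
Given $\alpha$, there are $\ll d(\alpha\OO_L) \leq d(\Nm\alpha)^{3m}$ choices for $z$.
The two bounds follow from (F6) and the divisor bound.
\end{proof}

\subsection{From Ideals to Vectors}

Suppose that $\fa$ or $\fb$ is divisible by $\fp\OO_L$ for a prime $\fp$ of $k$.
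Then $\Nm\fp \geq P_0$, and any generator of $\fa\fb$ in $\Gamma$ lies in $\fp\Gamma$.
By \eqref{Imprim} these terms are negligible.
There are $\ll N/P_0$ such $\fb$, so $v$ remains balanced when we delete them.
We thus assume that no ideal in the support of $u$ or $v$ is divisible by any $\fp\OO_L$.

We may restrict $\fb$ to the class of $\fc^{-1}$ for a fixed ideal $\fc$.
Choose a smooth compactly supported $\varphi$ on $L_\R^\times$ such that the sum of $\varphi(\varepsilon z)$ over the units $\varepsilon$ of $\OO_L$ is $1$ whenever $\Nm z/\Nm\fc \in [1/4,4]$.
For $z \in \fc$ and $w \in \fc^{-1}$ put
\[
v_z = \varphi(z/Z)\, v(z\fc^{-1}), \qquad u_w = u(w\fc).
\]
Our sum becomes $\sum_{wz \in \Gamma} u_w v_z \Phi(wz/H)$.
Here $w/W$ and $z/Z$ lie in a fixed compact subset of $L_\R^\times$, and we restrict the support of $u_w$ accordingly.
The vector $z$ is \emph{primitive} in $\fc$, meaning that it lies in no $\fp\fc$, and $w$ is primitive in $\fc^{-1}$.

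The characters of $\fc$ form the torus $L_\R/\fc^*$, where $\fc^*$ is the trace dual of $\fc$.
We write $\widehat v(\xi) = \sum_z v_z e^{2\pi i \operatorname{Tr}(\xi z)}$, and denote by $\operatorname{ann}(\xi)$ the annihilator of $\xi$ in $\OO$.
We claim that for every fixed $B$
\begin{equation} \label{Major}
\widehat v(\xi + \zeta) \ll Z^{3m}\LL^{-A} \quad \text{if } \operatorname{ann}(\xi) \neq 0, \ \ \Nm\operatorname{ann}(\xi) \leq \LL^B, \ \ |\zeta| \leq \LL^B/Z.
\end{equation}
To see this, put $q = \Nm\operatorname{ann}(\xi)$ and split $z$ into classes $z_0$ modulo $q\fc$.
Only the classes with $z_0\fc^{-1}$ prime to $q$ occur.
Each contributes a constant of modulus $1$ times the sum of $v(\fb)$ against the function
\[
\fb \mapsto \sum_{z\OO_L = \fb\fc, \ z \equiv z_0} \varphi(z/Z) e^{2\pi i \operatorname{Tr}(\zeta z)}.
\]
This comes from a smooth compactly supported function on the id\`ele class group of $L$ at level $q$, whose derivatives of order $j$ are $O(\LL^{Bj})$.
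Up to an error $O(\LL^{-A})$, its Fourier expansion involves only Hecke characters of size $\LL^{O_B(1)}$, and it has total mass $\LL^{O_B(1)}$.
So \eqref{Major} holds because $v$ is balanced.

Next we separate the variables.
We apply Fourier inversion to $\Phi(wz/H)$, viewed as a function of $(w/W, z/Z)$ and multiplied by a fixed smooth cutoff.
By Lemma \ref{Incidence}, the frequencies larger than $\LL$ are negligible.
Let $n_0$ be the index of $\Gamma$ in $\Pi \cap \OO_L$.
When $wz \in \Pi$, the condition $wz \in \Gamma$ depends only on the classes of $w$ modulo $n_0\fc^{-1}$ and $z$ modulo $n_0\fc$, so we fix these classes.
We absorb the exponentials and the congruence conditions into $u_w$ and $v_z$, which preserves \eqref{Major}.
It remains to show that
\begin{equation} \label{Goal}
S = \sum_{wz \in \Pi} u_w v_z \ll X^{2/3}\LL^{-A}.
\end{equation}

\subsection{The Large Sieve}

For $\zeta \in L_\R$ put
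\[
E(\zeta) = \sum_{\Nm\fr \ll Z^m H^{-m\delta}} \frac{d(\fr)}{\Nm\fr} \sum_{\operatorname{ann}(\xi) = \fr} |\widehat v(\xi+\zeta)|^2.
\]

\begin{lem} \label{LargeSieve}
We have $E(\zeta) \ll Z^{6m}\LL^{O(1)}$ for all $\zeta$.
For every fixed $B$ we have $E(\zeta) \ll Z^{6m}\LL^{-A}$ when $|\zeta| \leq \LL^B/Z$.
\end{lem}

\begin{proof}
For $1 \leq R \ll ZH^{-\delta}$, let $\Xi$ be the set of $\xi$ with $R^m \leq \Nm\operatorname{ann}(\xi) < 2R^m$.
We fix $\xi \in \Xi$ and count the $\xi' \in \Xi$ within $1/Z$ of it, lifting both to nearby elements of $L$.
By (F1) there is a nonzero $r \in \operatorname{ann}(\xi')$ of size $O(R)$.
Then $r\xi'$ is a point of $\fc^*$ within $O(R/Z) = o(1)$ of $r\xi$, so $r$ determines $\xi'$.

To count the possible $r$, fix $k$-linear coordinates on $L$ in which $\fc^* \subseteq \OO^3$.
The annihilators of the three coordinates of $\xi$ in $k/\OO$ divide $\operatorname{ann}(\xi)$, and a fixed multiple of their product kills $\xi$.
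So one coordinate $\xi_1$ has an annihilator $\fr_1$ with $R^{m/3} \ll \Nm\fr_1 \ll R^m$.
The map $r \mapsto r\xi_1$ is a bijection from $\OO/\fr_1$ to $\fr_1^{-1}/\OO$, and for our $r$ the element $r\xi_1$ is within $O(R/Z)$ of $\OO$.
By (F1) this leaves $\ll 1 + \Nm\fr_1 (R/Z)^m$ classes modulo $\fr_1$, each with $\ll R^m/\Nm\fr_1$ elements of size $O(R)$.
The number of $\xi'$ is therefore $\ll R^m(R^{-m/3} + H^{-m\delta})$.

By (F5), for every $\epsilon > 0$ the set $\Xi$ contributes
\[
\ll_\epsilon R^\epsilon (R^{-m/3} + H^{-m\delta}) Z^{6m}\LL^4
\]
to $E(\zeta)$.
Summing over dyadic $R^m$ gives the first bound.
It also shows that the $\fr$ with norm above a suitable power of $\LL$ contribute $\ll Z^{6m}\LL^{-A}$.
For the other $\fr$ we use \eqref{Major}, and the second bound follows.
\end{proof}

\subsection{Cross Products}

Choose a $k$-linear form $\ell$ on $L$ with kernel $\Pi$, and a nonzero alternating $k$-trilinear form $\det$ on $L$.
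The pairing $\ell(wz)$ is nondegenerate, so we can define $z_1 \times z_2 \in L$ by
\[
\ell((z_1 \times z_2) z) = \det(z_1, z_2, z), \quad z \in L.
\]
Let $\fM \cong \wedge^2_\OO \fc$ be the lattice spanned by the cross products of elements of $\fc$.
We scale $\det$ so that $\fc^{-1} \subseteq \fM$.
The \emph{content} of a nonzero $w \in \fM$ is the smallest ideal $\ft$ with $w \in \ft\fM$.
As our $w$ are primitive in $\fc^{-1}$, their contents lie in a fixed finite set, so we may assume that they all equal $\ft$.

Let $\psi \geq 0$ be smooth and compactly supported on $L_\R^\times$, with $\psi(w/W) \geq 1$ whenever $u_w \neq 0$.
By Cauchy--Schwarz,
\[
|S|^2 \ll W^{3m}\LL^4 T, \qquad T = \sum_{w \in \fM \text{ of content } \ft} \psi(w/W) \Big| \sum_{\ell(wz) = 0} v_z \Big|^2.
\]
In view of \eqref{Sizes}, the bound \eqref{Goal} will follow from
\begin{equation} \label{GoalT}
T \ll X^{2/3} Q^m \LL^{-A}.
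\end{equation}

We expand the square as a sum over $z_1, z_2$.
Primitivity gives $kz_1 \cap \fc = \OO z_1$, and a coset of $\OO z_1$ has $O(1)$ elements of size $O(Z)$.
So the pairs that are linearly dependent over $k$ contribute $\ll I(\OO)\LL^4$, which is acceptable by Lemma \ref{Incidence} and \eqref{Sizes}.

For an independent pair we have $z_1 \times z_2 = \Delta w$ with $\Delta \in k^\times$.
Comparing contents and sizes shows that $\Delta \in \ft^{-1}$ and $|\Delta| \ll Q$.
We detect the content of $w$ by M\"obius inversion.
The independent pairs then contribute $\sum_\Delta \sum_\fd \mu(\fd) T(\Delta,\fd)$, where
\[
T(\Delta,\fd) = \sum_{z_1 \times z_2 \in \fq\fM} v_{z_1} \overline{v_{z_2}}\, \psi\Big(\frac{z_1 \times z_2}{\Delta W}\Big), \qquad \fq = \Delta\ft\fd.
\]
Given $\Delta$, the elements $z_1$ and $w = (z_1 \times z_2)/\Delta \in \fd\fM$ determine $z_2$ modulo $\OO z_1$.
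Hence $T(\Delta,\fd) \ll I(\fd)\LL^4$.
There are $O(Q^m)$ values of $\Delta$, so by Lemma \ref{Incidence} the terms with $\Nm\fd > H^{m\delta}$ are negligible.

We also wish to discard those $\Delta$ that have a conjugate of absolute value at most $\eta Q$, where $\eta = \LL^{-B}$.
There are $\ll \eta Q^m$ of them.
Before M\"obius inversion each contributes $\ll I(\OO)\LL^4$, so they are acceptable in \eqref{GoalT} once $B$ is large in terms of $A$.
For the remaining pairs $(\Delta,\fd)$ we get from \eqref{Sizes} that
\begin{equation} \label{Moduli}
(\eta Q)^m \ll \Nm\fq \ll Z^m H^{-m\delta}.
\end{equation}

For these pairs, the weight in $T(\Delta,\fd)$ is a function of $(z_1/Z, z_2/Z)$ whose derivatives of order $j$ are $O(\eta^{-j})$.
After multiplication by a fixed smooth cutoff, its Fourier transform at $\omega = (\omega_1, \omega_2) \in L_\R^2$ is $O_j((1+\eta|\omega|)^{-j})$, uniformly in $\Delta$.

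Since $z_1$ and $z_2$ are primitive, each is part of a basis of $\fc$ locally at every prime of $k$.
So $z_1 \times z_2 \in \fq\fM$ if and only if $z_2 \equiv r z_1$ modulo $\fq\fc$ for some $r \in (\OO/\fq)^\times$, and this $r$ is unique.
By orthogonality, for all $\zeta_1, \zeta_2 \in L_\R$ we have
\begin{align*}
\Big| \sum_{z_1 \times z_2 \in \fq\fM} v_{z_1}\overline{v_{z_2}}\, e^{2\pi i \operatorname{Tr}(\zeta_1 z_1 - \zeta_2 z_2)} \Big|
&= \frac{1}{\Nm\fq^3} \Big| \sum_{r \in (\OO/\fq)^\times} \sum_{\fq\xi = 0} \widehat v(r\xi + \zeta_1) \overline{\widehat v(\xi+\zeta_2)} \Big| \\
&\leq \frac{1}{\Nm\fq^2} \sum_{\fq\xi = 0} \big( |\widehat v(\xi+\zeta_1)|^2 + |\widehat v(\xi+\zeta_2)|^2 \big).
\end{align*}

We sum this over $(\Delta,\fd)$.
A fractional ideal has $\ll (1 + \log \eta^{-1})^m \ll \LL$ generators $\Delta$ in our range, so each $\fq$ arises $\ll d(\fq)\LL$ times.
By \eqref{Moduli}, a point $\xi$ with annihilator $\fr$ thus receives total weight
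\[
\ll \LL \sum_{\fq \,:\, \fr \mid \fq} \frac{d(\fq)}{\Nm\fq^2} \ll \frac{\LL^3}{(\eta Q)^m} \cdot \frac{d(\fr)}{\Nm\fr}.
\]
The remaining part of $T$ is therefore
\[
\ll_j \frac{\LL^3}{(\eta Q)^m} \int_{L_\R^2} \frac{E(\omega_1/Z) + E(\omega_2/Z)}{(1+\eta|\omega|)^j}\, d\omega.
\]
For $|\omega| \leq \LL/\eta$ we use the second bound of Lemma \ref{LargeSieve}.
Elsewhere we use the first bound and take $j$ large.
The result is $\ll Z^{6m}Q^{-m}\LL^{-A}$.
By \eqref{Sizes} this proves \eqref{GoalT}, and with it Proposition \ref{TypeII}. \qed

\section{Counting Primes} \label{SecSieve}

We now prove Theorem \ref{Primes}. Put $f = a - \kappa b$.
By the prime ideal theorem $\sum b(\fn)\Lambda(\fn) = (\int h + o(1)) X^{2/3}$, so we must show that
\begin{equation} \label{Diff}
\sum_\fn f(\fn)\Lambda(\fn) = o(X^{2/3}).
\end{equation}
Only $O(P\LL)$ prime powers of norm $O(X)$ fail to be $P$-rough, so we restrict to $P$-rough $\fn$.

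Let $U = X^{1/3}$, and let subscripts denote restrictions on the norm.
For $\Nm\fn > U$, Vaughan's identity writes $\Lambda(\fn)$ as the sum of $\sum_{\fa\fb = \fn} u(\fa)v(\fb)$ over the three pairs
\[
(u,v) = (\mu_{\leq U}, \log\Nm), \quad (-\mu_{\leq U} * \Lambda_{\leq U}, 1), \quad (\mu_{>U}, \Lambda_{>U} * 1).
\]
We restrict all these functions to $P$-rough ideals.
Then $u(\fa)$, $v(\fb)$, and the product $u(\fa)v(\fb)$ are all $O_\tau(\LL)$.
Fix a small $\delta > 0$ and put $J = [X^{1/3+\delta}, X^{1/2-\delta}]$.
We split the terms into three ranges.

\subsection{A Small Factor}

The terms with $\Nm\fa \leq U$ come from the first two pairs.
In the first $|u| \leq 1$, and in the second $|u| \leq \log\Nm$.
We apply Proposition \ref{TypeI} with $Y = P$, with $1/3$ in place of $\delta$, and with $F_\fa(t) = \log(tX/\Nm\fa)/(2\LL)$ or $F_\fa = 1$ respectively.
The main terms for $a$ and $\kappa b$ cancel.
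We have $V'(P) \ll 1/(\tau\LL)$, and the sum of $1/\Nm\fa$ over the $P$-rough $\fa$ of norm at most $X$ is $O(1/\tau)$.
So these terms contribute
\begin{equation} \label{ErrI}
\ll (\tau^{-2} e^{-\epsilon/\tau} + o(1)) X^{2/3},
\end{equation}
with $\epsilon$ and the implied constant independent of $\tau$ and $\delta$.

\subsection{The Missing Ranges}

In the terms with $\Nm\fa > U$, both factors have norm $\gg X^{1/3}$, and the smaller has norm $\ll X^{1/2}$.
Suppose that neither norm lies in $J$.
Then the smaller one lies in a union of $O(\delta\LL)$ dyadic intervals.
By (F4), the sum of the reciprocal norms of the $P$-rough ideals in these intervals is $O_\tau(\delta)$.
We bound $|f|$ by $a + \kappa b$ and $|uv|$ by $O_\tau(\LL)$.
Then we sum over the larger factor by Proposition \ref{TypeI}, with $Y = P$ and with $1/7$ in place of $\delta$.
These terms contribute
\begin{equation} \label{ErrGap}
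\ll_\tau (\delta + o(1)) X^{2/3}.
\end{equation}

\subsection{The Bilinear Range}

In the remaining terms exactly one factor has norm in $J$.
We absorb the condition $\Nm\fa > U$ into $u$.
Exchanging names if necessary, we may assume that the factor with norm in $J$ is $\fb$.
We split $J$ dyadically, so that $v$ is supported on $N < \Nm\fb \leq 2N$.

Let $\varphi_0 \geq 0$ be smooth, supported on $[-1,1]$, with integral $1$, and put $\eta_0 = \exp(-\LL^{1/10})$.
We approximate $v$ by
\[
v^\sharp(\fb) = \frac{\rho(\Nm\fb)}{c_L V(P_0)} \mathbf 1_{\fb \text{ is } P_0\text{-rough}}, \qquad
\rho(t) = \frac{1}{\eta_0 t} \sum_{\fn} v(\fn)\, \varphi_0\Big(\frac{\log(t/\Nm\fn)}{\eta_0}\Big).
\]
By (F2) we have $\rho^{(j)} \ll \LL (\eta_0 N)^{-j}$ for every $j \geq 0$, and so $v^\sharp \ll \LL^2$.

\begin{lem}
The function $v - v^\sharp$ is balanced.
\end{lem}

\begin{proof}
Let $\chi$ have size at most $\LL^B$.
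We may take $\chi$ primitive, as $P_0$-rough ideals are prime to its modulus.
By (F2) and (F4), for $t \leq 4N$ the sum of $\chi(\fb)$ over the $P_0$-rough $\fb$ with $\Nm\fb \leq t$ is $V(P_0)$ times the main term in (F2), up to an error $O(N\exp(-\gamma'\sqrt\LL))$ with $\gamma' > 0$.
By partial summation, and up to $O(N\LL^{-A})$, the sum $\sum_{\Nm\fb \leq t} v^\sharp(\fb)\chi(\fb)$ therefore vanishes for nonprincipal $\chi$ and equals $\int_0^t \rho(s)s^{i\sigma}ds$ for $\chi = \Nm^{i\sigma}$.

The measure $\rho(s)\,ds$ spreads the mass $v(\fn)$ over those $s$ with $|\log(s/\Nm\fn)| \leq \eta_0$.
So the last integral differs from $\sum_{\Nm\fn \leq t} v(\fn)\Nm\fn^{i\sigma}$ by $O(\eta_0 N\LL^{O_B(1)})$.
This settles the principal case.

It remains to bound the sums of $v\chi$ for nonprincipal $\chi$.
We discard the $O(N/P)$ ideals in the support of $v$ that have two prime factors (possibly equal) of the same norm.
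We write the others as $\fb = \fP\fb'$ with $\fP$ the prime factor of largest norm, so that $\Nm\fP \geq P$.
For fixed $\fb'$, each possible $v(\fP\fb')$ is a sum of $O_\tau(1)$ terms.
Each term is a constant of size $O(\LL)$, or $\pm\log\Nm\fP$, times the indicator function of an interval in $\Nm\fP$.
Summing over $\fP$ by (F3), and then over $\fb'$, gives $O(N\LL^{-A})$.
\end{proof}

Proposition \ref{TypeII} now shows that $v - v^\sharp$ contributes $O(X^{2/3}\LL^{-A})$.
In the contribution of $v^\sharp$ we have $\Nm\fa \ll X^{2/3-\delta}$.
So we can apply Proposition \ref{TypeI} with $Y = P_0$ and with $F_\fa(t)$ a constant multiple of $\rho(tX/\Nm\fa)/\LL$.
The main terms cancel, and the errors are again $O(X^{2/3}\LL^{-A})$.

Combining this with \eqref{ErrI} and \eqref{ErrGap}, we get
\[
\limsup_{X \to \infty} X^{-2/3} \Big| \sum_\fn f(\fn)\Lambda(\fn) \Big| \leq O(\tau^{-2}e^{-\epsilon/\tau}) + O_\tau(\delta).
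\]
Letting $\delta \to 0$ and then $\tau \to 0$ proves \eqref{Diff}, and thus Theorem \ref{Primes}. \qed

\section{Proof of Theorem \ref{Main}} \label{SecProof}

\subsection{Specializing a Cover}

\begin{proof}[Proof of Theorem \ref{Spec}]
Choose a coordinate on $\PP^1_k$ in which $t_0 = \infty$.
Scale it so that the branch points are the conjugates of $-\theta_0$, for an algebraic integer $\theta_0$ generating a cubic extension $L/k$.
The branch locus is then cut out by $F(x,y) = \Nm_{L/k}(x + y\theta_0)$.

By spreading out, there is a finite set $S$ of places of $k$ such that $\pi$ extends to a finite \'etale cover of the complement of $F = 0$ in $\PP^1$ over the ring of $S$-integers.
We include in $S$ the infinite places and the primes dividing $|G|$.
For $x,y \in \OO$ not both zero, the field $K_{x/y}$ is then unramified at each prime outside $S$ that does not divide $F(x,y)$.
In particular $K_\infty$ is unramified outside $S$.

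By Krasner's lemma, if $t$ is close enough to $\infty$ at a place, then the fibers over $t$ and $\infty$ are isomorphic over the completion at that place.
Choose a positive integer $M$, divisible by every prime in $S$, such that this applies at each of these primes when $1/t$ is locally divisible by $M$.
We apply Theorem \ref{Primes} with $\theta = M\theta_0$, and with $\Phi$ supported in a small neighborhood of $1$ and positive at $1$.

There are $O(X^{1/2})$ proper prime powers of norm $O(X)$, and each has $O(1)$ generators with $\Phi(\alpha/H) \neq 0$.
So we obtain $\gg H^{2m}/\log H$ pairs $x,y \in \OO$ of size $O(H)$ for which $x + My\theta_0$ generates a prime $\fP$ of $L$, lying over a prime $\fp \notin S$ of $k$.
Put $t = x/(My)$.
The element $x$ is congruent modulo $M$ to a generator of $\fP$, so it is a unit at the primes in $S$.
Our choice of $\Phi$ makes $1/t$ small at the infinite places.
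Hence $K_t$ and $K_\infty$ ramify at the same places of $S$.
As $F(x,My)$ generates a power of $\fp$, the field $K_t$ is unramified outside $S \cup \{\fp\}$.

Let $k'$ be the compositum of all extensions of $k$ of degree at most $|G|$ that are unramified outside $S$.
It is a number field by Hermite's theorem.
Since $C$ is geometrically connected, $K_t$ is a $G$-extension linearly disjoint from $k'$ for all $t$ outside a thin subset of $\PP^1(k)$, see \cite[Chapter 3]{SerT}.
The pairs $(x,y)$ that map to this subset form a thin subset of $k^2$.
By Cohen's theorem \cite[Section 13.1]{SerM}, a thin subset of $k^2$ has $O(H^{3m/2}\log H)$ integral points of size $O(H)$, so we may discard these pairs.

For the remaining pairs, $K_t$ is a $G$-extension not contained in $k'$, so it does ramify at $\fp$.
Each $\fp$ arises from $O(1)$ pairs and has norm $O(H^{3m})$.
The theorem follows on rescaling $H$.
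\end{proof}

\subsection{Twisting a Cover}

\begin{proof}[Proof of Theorem \ref{Main}]
By the Riemann existence theorem there is a $G$-cover $C \to \PP^1$ over $\overline\Q$ with branch cycles $g_1$, $g_2$, $(g_1g_2)^{-1}$ at $u = 0, \infty, 1$, and no other branch points.
Let $k_1$ be a number field that contains the cube roots of unity and over which this cover and its automorphisms are defined.

The ramification index over $0$ divides $3$, so $k_1(C)$ embeds over $k_1(u)$ into $\overline\Q((u^{1/3}))$.
The coefficients of an algebraic Laurent series lie in a number field.
After enlarging $k_1$ we may therefore assume that
\begin{equation} \label{Embed}
k_1(C) \subseteq k_1((u^{1/3})).
\end{equation}
By Golod--Shafarevich \cite{GS}, some number field $k_2$ has an infinite unramified Galois pro-$3$ extension $\Omega$.
We set $k_0 = k_1k_2$.

Let $k \supseteq k_0$ be a number field.
Then $\Omega k/k$ is also an infinite unramified pro-$3$ extension, so $k$ has an unramified cyclic cubic extension $L$.
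By Kummer theory $L = k(c^{1/3})$ for some $c \in k^\times$.
Let $\pi$ be the normalization of the pullback of $C_k \to \PP^1_k$ along $u = cs^3$.

The intersection of $\overline\Q(C)$ and $\overline\Q(s)$ is Galois over $\overline\Q(u)$ and unramified at $u = 1$.
Its Galois group is thus a quotient of $G$ in which $g_1g_2$ is trivial, so it is trivial by our assumption.
Therefore $\pi$ is a $G$-cover over $k$.
By Abhyankar's lemma it is unramified over $s = 0$ and $s = \infty$.
Since $g_1g_2 \neq 1$, its branch locus is given by $cs^3 = 1$.
This is a closed point of degree $3$ because $c$ is not a cube in $k$.

By \eqref{Embed}, the function field of the cover $\pi$ embeds over $k(s)$ into $L((s))$.
So the splitting field of the fiber over $s = 0$ is contained in $L$, and is unramified over $k$.
We apply Theorem \ref{Spec} with $t_0 = 0$.
It gives $\gg X^{2/3}/\log X$ primes $\fp \nmid |G|$ of norm at most $X$, each of which is the only ramified prime of some $G$-extension of $k$.
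These extensions are tame because $\fp \nmid |G|$, and they split completely at infinity because $k$ has no real places.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Monster}]
Let $G$ be the Monster.
Thompson \cite{Tho} constructed a $G$-cover over $\Q$ with three rational branch points and ramification indices $2$, $3$, and $29$.
We place these at $0$, $\infty$, and $1$ respectively, and pull back along
\[
s \mapsto \frac{(2s^3+1)^2}{8s^3} = 1 + \frac{(2s^3-1)^2}{8s^3}.
\]
Over $\overline\Q$ this map is Galois with group $S_3$, so the pullback is again a $G$-cover.
The map has ramification index $2$ over $0$ and $1$, and index $3$ over $\infty$.
By Abhyankar's lemma the pullback is branched exactly along $2s^3 = 1$.
The corollary now follows from Theorem \ref{Spec}, with $S$ the set of primes ramified in $K_{t_0}$ for any one $t_0 \in \PP^1(\Q)$.
\end{proof}

\end{document}
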